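# The right angle is the threshold for local well-posedness of compressible Euler flows near corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the polygons and polyhedra in which the isentropic compressible Euler equations with the slip boundary condition are locally well-posed for smooth data. They are exactly those whose angles do not exceed $\pi/2$. The positive result holds in two and three dimensions, for large data with vorticity and variable entropy, at any Mach number. It allows curved walls at all non-obtuse planar corners and at all acute edges. On the other hand, at every obtuse or re-entrant wedge there are arbitrarily small, $C^\infty$, irrotational data with infinitely many bounded entropy solutions on every sufficiently short time interval. The non-uniqueness is caused by the corner singularity of a diffracted sound wave, and no shock is involved.

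## 1. Introduction

Ducts and chambers have corners, and one would like to know whether the motion of an inviscid gas in such a container is determined, for a short time, by a smooth initial state. In this paper we show that the answer depends on the angles, and that the right angle is the critical one.

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain with outer normal $n$. An isentropic polytropic gas in $\Omega$ is governed by
$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\\
u\cdot n=0\ \text{ on }\partial\Omega,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}\tag{1.1}
$$
The pressure, enthalpy and energy are
$$
p=\frac{\rho^\gamma}{\gamma},\qquad h=\frac{\rho^{\gamma-1}}{\gamma-1},\qquad E=\frac12\rho|u|^2+\frac p{\gamma-1},\qquad\gamma>1 .
$$
If the entropy $S$ is variable, we put $\sigma=e^{S/\gamma}$ and replace $\rho$ by $\sigma\rho$ in $p$ and $h$. With $D_t=\partial_t+u\cdot\nabla$, classical solutions of the full Euler system then satisfy
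$$
D_th+(\gamma-1)h\operatorname{div}u=0,\qquad D_tu+\sigma\nabla h=0,\qquad D_t\sigma=0,\qquad u\cdot n|_{\partial\Omega}=0. \tag{1.2}
$$
System (1.1) is the case $\sigma=1$. The data are *compatible up to order $k$* if the derivatives $\partial_t^ju|_{t=0}$, $j\le k$, computed from the equations, are tangent to $\partial\Omega$.

An *entropy solution* of (1.1) on $[0,T]$ is a bounded pair $(\rho,u)$ with $\operatorname{ess\,inf}\rho>0$ such that
$$
\begin{aligned}
&\iint \rho\varphi_t+\rho u\cdot\nabla\varphi+\int\rho_0\varphi(0)=0,\\
&\iint \rho u\cdot\phi_t+(\rho u\otimes u+pI):\nabla\phi+\int\rho_0u_0\cdot\phi(0)=0,\\
&\iint E\varphi_t+(E+p)u\cdot\nabla\varphi+\int E(\rho_0,u_0)\varphi(0)\ge0
\end{aligned}\tag{1.3}
$$
for all Lipschitz $\varphi\ge0$ and $\phi$ that vanish at $t=T$, with $\phi\cdot n=0$ on $\partial\Omega$. A Lipschitz solution without vacuum is unique among entropy solutions. This follows from the relative entropy argument of Dafermos and DiPerna [6, Ch. 5], whose test functions are admissible in (1.3).

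**Problem 1.** For which corners do all smooth compatible data without vacuum give rise to exactly one entropy solution for a short time?

In smooth domains the answer is positive, by the work of Ebin [11], Beirão da Veiga [1] and Schochet [26]. Osher [25] showed that corners can make hyperbolic problems ill-posed. Gazzola–Secchi [15] treat rectangular cylinders by symmetry. Godin [18] proves local existence in Sobolev spaces in planar domains with sufficiently small angles, and shows that Sobolev regularity can be lost otherwise. Fang–Xiang–Xiao [14], the starting point of this paper, treat small planar potential flows near a right angle between slightly curved walls. Huang–Li–Wang [20] treat planar compressible capillary waves with acute contact angles. For planar incompressible flow, see [23] for uniqueness at non-obtuse corners and [19] for the Sobolev orders that are propagated. These works do not cover general three-dimensional edges and vertices, and they do not decide whether a large angle destroys uniqueness.

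Non-uniqueness of entropy solutions goes back to De Lellis–Székelyhidi [10]. It is known for Lipschitz and for smooth data [4, 5], but there the solutions separate only after the flow has developed a discontinuity. For the sharpness of weak–strong uniqueness with rough incompressible data, see [3].

We solve Problem 1 for all polygons and polyhedra in Theorem 2.3. At a non-obtuse corner the difficulty is that the velocity is only $C^{1,\alpha}$, possibly with very small $\alpha$. We therefore differentiate only along particle paths and recover spatial regularity from a Neumann problem, in the spirit of [7, 11].

At a corner of angle $\omega\in(\pi/2,\pi)$, a sound wave creates a velocity proportional to $\nabla(r^\lambda\cos\lambda\theta)$, where $\lambda=\pi/\omega<2$. Its strain rate is unbounded. The key observation is that a Reynolds stress aligned with the compressed direction then draws energy from the wave fast enough to grow from zero. We construct such a stress and convert it into entropy solutions.

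The paper is organized as follows. Section 2 reformulates (1.2) and states the results. Sections 3 and 4 treat the linearized problem at non-obtuse corners, and Section 5 solves the nonlinear problem. Section 6 constructs the diffracted wave at an obtuse corner, Section 7 constructs the Reynolds stress, and Section 8 proves non-uniqueness.

## 2. Coordinate transformation and main results

We write $(\nabla v)_{ij}=\partial_jv_i$ and $\operatorname{curl}v=\nabla v-(\nabla v)^{\mathsf T}$.

Call $\Omega$ a *curvilinear polyhedron* if, in a neighborhood of $\overline\Omega$, it is given by finitely many smooth inequalities $r_i>0$, and at each point the gradients of the vanishing $r_i$ are linearly independent. The faces are $\Gamma_i=\overline\Omega\cap\{r_i=0\}$, with outer normals $n_i$. A *vertex* is a point on $d$ faces. We assume:

**(A1)** All interior angles between faces are at most $\pi/2$.

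**(A2)** If $d=3$, each closed edge either has angle less than $\pi/2$ at all its points, or joins two perpendicular planar faces.

A vector field is *tangent* if it is tangent to every face. The following transformation describes face-preserving maps by tangent fields.

**Lemma 2.1.** *There is a smooth map $Y(y,\xi)$, defined for $y\in\overline\Omega$ and small $\xi\in\mathbb R^d$, with $Y(y,0)=y$, $Y_\xi(y,0)=I$ and*
$$
r_i(Y(y,\xi))=r_i(y)+\nabla r_i(y)\cdot\xi\quad\text{for $y$ near }\Gamma_i. \tag{2.1}
$$
*If $\xi(y)$ is tangent and small in $C^1$, then $y\mapsto Y(y,\xi(y))$ is a diffeomorphism of $\overline\Omega$ preserving each face.*

*Proof.* Choose smooth symmetric bilinear maps $B(x)$ with $\nabla r_i\cdot B(v,v)+\nabla^2r_i(v,v)=0$ near $\Gamma_i$. They exist locally by linear independence, and globally by a partition of unity. Let $Y(y,\xi)=x(1)$, where $x''=B(x)(x',x')$, $x(0)=y$ and $x'(0)=\xi$. Then $r_i(x(s))$ is affine in $s$, which gives (2.1).

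For tangent $\xi$ we have $|\nabla r_i\cdot\xi|\le C\|\xi\|_{C^1}r_i$. Hence the map sends $\Omega$ into $\Omega$ and $\Gamma_i$ into $\Gamma_i$. It is injective because it is $C^1$-close to the identity. It is onto because the image of $\Omega$ is open and closed in $\Omega$. ∎

Given a small tangent field $\xi(t,y)$, set $X=Y(y,\xi)$, $F=\nabla X$ and $J=\det F$. Define
$$
v\circ X=X_t,\qquad W\circ X=Y_{\xi\xi}(\xi_t,\xi_t),\qquad \sigma\circ X=\sigma_0,\qquad \mu\circ X=\frac{J^{\gamma-1}}{(\gamma-1)h_0}.
$$
With $D_t=\partial_t+v\cdot\nabla$, the *linearized problem* is
$$
\begin{cases}
\mu D_t^2h-\operatorname{div}(\sigma\nabla h)=\operatorname{tr}\big((\nabla v)^2\big)+(\gamma-1)(\operatorname{div}v)^2,\\
(\sigma\nabla h+W)\cdot n=0\quad\text{on }\partial\Omega,\\
h=h_0,\quad D_th=-(\gamma-1)h_0\operatorname{div}u_0\quad\text{at }t=0 .
\end{cases}\tag{2.2}
$$
Its solution defines a new field $\tilde\xi=\mathcal T\xi$ by
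$$
\tilde\xi_{tt}=Z:=-Y_\xi^{-1}\,(\sigma\nabla h+W)\circ X,\qquad \tilde\xi(0)=0,\qquad\tilde\xi_t(0)=u_0 .\tag{2.3}
$$
We shall see in Section 5 that a fixed point of $\mathcal T$ solves (1.2).

For $H=h\circ X$, the weak form of (2.2) is
$$
\int_\Omega mH_{tt}\varphi+(G\nabla H+b)\cdot\nabla\varphi=\int_\Omega f\varphi\qquad(\varphi\in H^1),\tag{2.4}
$$
where $m=J\,\mu\circ X$, $G=\sigma_0JF^{-1}F^{-\mathsf T}$, $b=JF^{-1}W\circ X$, and
$$
f=J\big[\operatorname{tr}((\nabla v)^2)+(\gamma-1)(\operatorname{div}v)^2-\operatorname{div}W\big]\circ X .
$$
Apart from $y$, the coefficients $m,G$ depend only on $(\xi,\nabla\xi)$. The field $b$ depends also on $\xi_t$, and $f$ also on $(\xi_t,\nabla\xi_t)$. These dependences are smooth.

The main results are as follows.

**Theorem 2.1.** *Let $\Omega$ be a curvilinear polyhedron satisfying (A1)–(A2). Let $(h_0,u_0,\sigma_0)\in C^5(\overline\Omega)$, with $h_0,\sigma_0>0$ on $\overline\Omega$, be compatible up to order $3$. Then for some $T>0$ and $\alpha=\alpha(\Omega)>0$, system (1.2) has a solution*
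$$
(h,u,\sigma)\in C^1([0,T]\times\overline\Omega)\cap L^\infty\big(0,T;C^{2,\alpha}\times C^{1,\alpha}\times C^{1,\alpha}\big).
$$
*The time $T$ and the bounds depend only on $\Omega$, $\gamma$, the $C^5$ norm of the data and the lower bounds of $h_0,\sigma_0$. The solution is unique among Lipschitz solutions and, if $\sigma_0=1$, among entropy solutions. It depends continuously, in $C^1$, on the data.*

**Theorem 2.2.** *Let $\Omega$ coincide, near some edge point (corner point if $d=2$), with a wedge of angle $\omega\in(\pi/2,2\pi)\setminus\{\pi\}$. Then there are $T_0>0$ and data $(\rho_0,u_0)\in C^\infty(\overline\Omega)$, arbitrarily close to $(1,0)$ in $C^\infty$, with the following properties.*

1. *The velocity $u_0$ is a gradient, and $(\rho_0-1,u_0)$ vanishes to infinite order on $\partial\Omega$. In particular, the data are compatible to all orders.*
2. *For every $T\in(0,T_0]$, problem (1.1) has uncountably many entropy solutions on $[0,T]$.*

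**Theorem 2.3.** *Let $\Omega$ be a Lipschitz polygon or polyhedron with flat faces. The following are equivalent.*

1. *All interior (dihedral) angles are at most $\pi/2$.*
2. *For all smooth data without vacuum, compatible to all orders, (1.1) has a local Lipschitz solution.*
3. *For all such data, (1.1) has exactly one entropy solution on $[0,T]$ for every sufficiently small $T$.*

**Remark 2.1.** For $d=2$, Theorem 2.1 allows right angles between arbitrarily curved walls. It needs none of the smallness, irrotationality and flatness assumptions of [14], although its regularity class is different. The solutions need not retain the smoothness of the data; compare [18].

**Remark 2.2.** Theorem 2.2 concerns the isentropic system. We make no claim about curved obtuse corners, or about right-angled edges with curved faces in three dimensions.

## 3. The linearized problem (I): Schauder estimates near the corners

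For the homogeneous Neumann problem in non-obtuse polyhedra, $C^{2,\alpha}$ regularity is due to Edelen–Li [12]. We need curved faces and nonzero boundary data, so we give a proof by Campanato's method.

**Lemma 3.1.** *Assume (A1)–(A2). There is $\alpha_0\in(0,1)$ such that the following holds for $0<\alpha<\alpha_0$. Let $0<\sigma\in C^{1,\alpha}(\overline\Omega)$, $f\in C^\alpha(\overline\Omega)$ and $g_i\in C^{1,\alpha}(\Gamma_i)$. Suppose that $g_i$ and its tangential gradient vanish at the vertices. If $d=3$, suppose also that $g_i=0$ on the faces adjacent to right-angled edges. Then every $H^1$ solution of*
$$
\operatorname{div}(\sigma\nabla h)=f\ \text{ in }\Omega,\qquad \sigma\partial_{n_i}h=g_i\ \text{ on }\Gamma_i
$$
*satisfies $\|h\|_{C^{2,\alpha}}\le C\mathcal D$, where $\mathcal D=\|f\|_{C^\alpha}+\sum\|g_i\|_{C^{1,\alpha}}+\|h\|_{L^2}$. The constant depends only on $\Omega$, $\alpha$, $\|\sigma\|_{C^{1,\alpha}}$ and $\min\sigma$.*

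*Proof.* We prove the local version by induction on the number $k$ of faces through a point. The case $k\le1$ is classical. The constants depend only on bounds for the local geometry, so they are uniform under magnification. Let $k\ge2$, and let $\Sigma$ be the intersection of the $k$ faces. Take $x_0\in\Sigma$ as the origin, and let $\mathcal C$ be the tangent cone there.

**Step 1.** We claim that, for some $\alpha_0>0$, every homogeneous $H^1_{\rm loc}$ Neumann harmonic function $\varphi$ on $\mathcal C$ of degree less than $2+\alpha_0$ is a polynomial of degree at most $2$.

If $k=2$ and the angle is $\omega$, the degrees are $j\pi/\omega+l$ with integers $j,l\ge0$, and $l=0$ if $d=2$. The functions with $j=0$ or $\omega=\pi/2$ are polynomials. The claim follows, uniformly along edges by (A2).

Let $k=3$. The degrees form a discrete set and there are finitely many vertices, so it suffices to consider a degree $\beta\in(0,2]$. By the case $k=2$ of the lemma, $\varphi\in C^2(\overline{\mathcal C}\setminus\{0\})$. Put $j=\lceil\beta\rceil$, $a=\beta-j\in(-1,0]$ and $w=|\nabla^j\varphi|$. By reflection in the faces, $w$ is subharmonic with Neumann condition away from the edges. Hence
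$$
\Delta_{S^2}w+a(a+1)w\ge0
$$
in the same sense on the spherical triangle $\mathcal C\cap S^2$, where $w$ is bounded.

Test this with logarithmic cutoffs that are radial about the three corners. They satisfy the Neumann condition, and their Laplacians tend to zero in $L^1$. We obtain $a(a+1)\int w\ge0$, so $w=0$ if $a<0$. If $a=0$, the same test applied to $\Delta_{S^2}w^2=2|\nabla^{j+1}\varphi|^2$ gives $\nabla^{j+1}\varphi=0$. This proves the claim.

Let $\|\cdot\|_r$ be the $L^2$ mean over the part of $B_r$ in the domain. Expanding in homogeneous functions, we find for each Neumann harmonic $\varphi\in H^1(\mathcal C\cap B_1)$ a Neumann harmonic polynomial $P_*$ of degree at most $2$ with
$$
\|P_*\|_1\le\|\varphi\|_1,\qquad\|\varphi-P_*\|_r\le r^{2+\alpha_0}\|\varphi\|_1.\tag{3.1}
$$

**Step 2.** Call a quadratic polynomial $P$ *adapted* if it satisfies the equation at $0$, and each $\sigma\partial_{n_i}P-g_i$ vanishes at $0$ together with its gradient along $\Gamma_i$. Let $|P|$ be the size of its coefficients. We claim that for every $\tau\in T_0\Sigma$ there is an adapted $P$ with $P(0)=0$, gradient $\tau$ along $\Sigma$, and
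$$
|P|\le C\big(|\tau|+\|f\|_{C^\alpha}+\textstyle\sum\|g_i\|_{C^{1,\alpha}}\big).
$$

At a vertex or a right-angled edge, the hypotheses allow $P=\tau\cdot x+c|x|^2$. At an acute edge, the boundary conditions first determine the rest of $\nabla P(0)$. For $A=\nabla^2P$ they then prescribe $An_i\cdot e$ and $An_i\cdot(e\times n_i)$, $i=1,2$, where $e$ is the direction of the edge. The first pair determines the normal part of $Ae$. The second determines the trace-free part of the normal block, because $\sin2\omega\ne0$. Adding a multiple of $I$ fixes the equation.

Consequently, any $P_*$ as in (3.1) becomes adapted to zero data after we add a quadratic form of size $O(|\nabla P_*(0)|)$.

**Step 3.** Let $P$ be adapted, and put $e(r,P)=r^{-2-\alpha}\|h-P\|_r$ and $\mathcal D_P=\mathcal D+|P|$. In $B_r$, the function $h-P$ has interior data $O(\mathcal D_Pr^\alpha)$ and boundary data $O(\mathcal D_Pr^{1+\alpha})$. Flatten the faces by a diffeomorphism with derivative $I$ at $0$. Caccioppoli's inequality and harmonic replacement give a Neumann harmonic $\varphi$ on $\mathcal C\cap B_{r/2}$ with
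$$
\|h-P-\varphi\|_{r/2}\le Cr\|h-P\|_r+C\mathcal D_Pr^{2+\alpha}.
$$
Apply (3.1) at scale $r/2$, and correct $P_*$ as in Step 2. The correction and the flattening cause relative errors $O(r)$. Fixing first $\vartheta$ and then $r_0$ small, we obtain for $r\le r_0$ an adapted $P'$ with
$$
e(\vartheta r,P')\le\tfrac12e(r,P)+C\mathcal D_P,\qquad
|\nabla^j(P'-P)(0)|\le Cr^{2+\alpha-j}\big(e(r,P)+\mathcal D_P\big)
$$
for $j\le2$. We iterate, using $\sum_l(\vartheta^lr_0)^\alpha<\infty$. This gives an adapted $P_{x_0}$ with $|P_{x_0}|+e(r,P_{x_0})\le C\mathcal D$ for all $r\le r_0$.

**Step 4.** Let $x$ be at small distance $\delta>0$ from $\Sigma$, with nearest point $x_0$. Magnify $B_{2c\delta}(x)$ by $\delta^{-1}$, where $c$ is a small constant. There $\delta^{-2-\alpha}(h-P_{x_0})$ solves a problem of the same type with data $O(\mathcal D)$, and at most $k-1$ faces meet. If $g_i=0$ on a planar face, then also $\partial_{n_i}P_{x_0}=0$ on that face, so the hypotheses persist. By induction,
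$$
|\nabla^2h(x)-\nabla^2P_{x_0}|\le C\mathcal D\delta^\alpha,\qquad[\nabla^2h]_{C^\alpha(\Omega\cap B_{c\delta}(x))}\le C\mathcal D.
$$
Comparing on a common ball, Step 3 also gives $|\nabla^2P_{x_0}-\nabla^2P_{x_0'}|\le C\mathcal D|x_0-x_0'|^\alpha$. These three bounds prove the lemma. ∎

## 4. The linearized problem (II): higher order estimates

On a Lipschitz domain in dimension $2$ or $3$, there is $q_0\in(3,6]$ such that the Neumann Laplacian is invertible, modulo constants, from $W^{1,q}$ to $(W^{1,q/(q-1)})^*$ for $2\le q\le q_0$ [13, 17]. By perturbation, the same holds for coefficient matrices uniformly close to $I$. Fix
$$
3<q<q_0,\qquad 6\le r<\infty\ \text{ with }\ \frac1r\le\frac1q-\frac1{q_0},\qquad 0<\alpha<\min\Big\{\alpha_0,1-\frac3q\Big\}.
$$

Equations (1.2) determine the formal time derivatives at $t=0$ of the flow map $X=Y(y,\xi)$ and of $H=h\circ X$. Denote those of $\xi$ and $H$ by $\xi_k\in C^2$ and $H_k\in C^1$, $k\le4$. Compatibility says that formally $r_i(X)=O(t^5)$ on $\Gamma_i$. By (2.1), every $\xi_k$ is tangent.

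Put $\xi^a=\sum_{k\le4}t^k\xi_k/k!$. Let $\mathcal K(M,T)$ consist of the tangent fields $\xi=\xi^a+\zeta$ on $[0,T]$ with $\partial_t^k\zeta(0)=0$ for $k\le4$ and
$$
\|\zeta_{tt}\|_{L^\infty C^{1,\alpha}}+\|\partial_t^4\zeta\|_{L^\infty H^1}+\|\partial_t^5\zeta\|_{L^\infty L^2}\le M .
$$

**Proposition 4.1.** *There are $M,T_*>0$ with the following property. If $T\le T_*$ and $\xi\in\mathcal K(M,T)\cap C^\infty([0,T];C^{1,\alpha})$, then (2.2) has a unique solution and $\mathcal T\xi\in\mathcal K(M,T)$. Moreover, $H$ is bounded in $W^{2,\infty}(0,T;W^{1,q})\cap W^{3,\infty}(0,T;H^1)$, uniformly in $\xi$.*

*Proof.* Constants $C_0$ depend only on the data, and constants $C_M$ also on $M$. We always take $T$ small in terms of $M$.

The functions $H_k$ satisfy (2.4) and its first two time derivatives at $t=0$. Indeed, the differential equation in (2.2) is a consequence of (1.2). The boundary condition holds to this order because formally $Z=\xi^a_{tt}+O(t^3)$, and $\xi^a_{tt}$ is tangent. The Hilbert space theory of linear wave equations (see [7]) therefore gives a unique solution $H\in C^3([0,T];H^1)\cap C^4([0,T];L^2)$. Set
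$$
N(t)=1+\sum_{k\le3}\|\partial_t^kH\|_{H^1}+\|\partial_t^4H\|_{L^2}.
$$

**Step 1. The coefficients.** Extend $g=\nabla\zeta_{tt}$ by zero to $t<0$. For almost every $y$ and all $s>0$,
$$
|g_t|\le 2M/s+s^{1/2}\|g_{tt}(\cdot,y)\|_{L^2(0,T)}.
$$
Optimizing in $s$ and integrating in $y$ gives $\|g_t\|_{L^3}^3\le CM^3T$. Also $|g|\le M$ and $\|g\|_{L^2}\le MT^2$. Thus $\xi$ is small in $C^{1,\alpha}$, and
$$
\|\xi_t\|_{C^{1,\alpha}}+\|\xi_{tt}\|_{W^{1,r}}+\|\partial_t^3\xi\|_{W^{1,3}}+\|\partial_t^4\xi\|_{L^2}\le C_0 .\tag{4.1}
$$
For $c\in\{m,G,b\}$, the chain rule yields
$$
\begin{aligned}
&\|c\|_{L^\infty}+\|c_t\|_{L^\infty}+\|c_{tt}\|_{L^r}+\|\partial_t^3c\|_{L^2}+\|f\|_{C^\alpha}+\|f_t\|_{L^2}+\|f_{tt}\|_{L^2}\le C_0,\\
&\|(m,G)_{tt}\|_{L^\infty}+\|\partial_t^3(m,G)\|_{L^3}+\|\partial_t^4c\|_{L^2}+\|\partial_t^3f\|_{L^2}\le C_M .
\end{aligned}\tag{4.2}
$$

**Step 2. Spatial regularity of $h$.** Regard (2.4) and its first two time derivatives as elliptic equations, and replace $\varphi$ by $\varphi/\sigma_0$. The principal matrix $G/\sigma_0$ is close to $I$, and the scalar sources are bounded by $C_0N$ in $L^2$. The sources in divergence form are, up to the factor $1/\sigma_0$,
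$$
b,\qquad G_t\nabla H+b_t,\qquad 2G_t\nabla H_t+G_{tt}\nabla H+b_{tt}.
$$
We obtain successively
$$
\|H\|_{W^{1,q_0}}+\|H_t\|_{W^{1,q_0}}+\|H_{tt}\|_{W^{1,q}}\le C_0N .
$$
In particular, $\|H_{tt}\|_{C^\alpha}\le C_0N$.

Lemma 3.1 applies to (2.2). Indeed, $W$ is quadratic in $v$, which vanishes at the vertices. Differentiating (2.1) twice gives $\nabla r_i\cdot W=-\nabla^2r_i(v,v)$, which vanishes on planar faces. Therefore $Z$ is tangent and
$$
\|h\|_{C^{2,\alpha}}+\|\nabla H\|_{L^\infty}+\|Z\|_{C^{1,\alpha}}\le C_0N.\tag{4.3}
$$

**Step 3. Time derivatives of $Z$.** Let $\mathcal V$ be the closure in $H^1$ of the tangent $C^1$ fields. For a tangent $C^1$ field $z$,
$$
\int_\Omega|\nabla z|^2=\int_\Omega(\operatorname{div}z)^2+\tfrac12|\operatorname{curl}z|^2-\sum_i\int_{\Gamma_i}z\cdot(z\cdot\nabla)n_i .
$$
By the trace inequality, $\|z\|_{H^1}\le C\|(\operatorname{div}z,\operatorname{curl}z,z)\|_{L^2}$ on $\mathcal V$.

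Let $\mathcal L(t)z$ consist of the trace and the antisymmetric part of $\nabla(Y_\xi z)F^{-1}$. Its coefficients are smooth functions of $(y,\xi,\nabla\xi)$. Since $\xi$ is small, the operator $(\mathcal L(t),\mathrm{id}):\mathcal V\to L^2$ is bounded below. It therefore has a left inverse that is smooth in $t$.

By (2.2) and (2.3), $\mathcal L(t)Z=\mathcal G$, where the trace part of $\mathcal G$ is $(f-mH_{tt})/J$. The antisymmetric part comes from
$$
\operatorname{curl}(\sigma\nabla h+W)=\nabla h\otimes\nabla\sigma-\nabla\sigma\otimes\nabla h+\operatorname{curl}W,
$$
and contains no second spatial derivatives of $H$ or $\xi$. Thus $\mathcal G,Z\in C^2([0,T];L^2)$, and so $Z\in C^2([0,T];\mathcal V)$.

The identity $\mathcal LZ_t=\mathcal G_t-\mathcal L_tZ$ gives $\|Z_t\|_{H^1}\le C_0N$. Solving (2.3) for $\nabla H$, we deduce
$$
\|\nabla H_t\|_{L^6}\le C_0N.\tag{4.4}
$$
Next we use $\mathcal LZ_{tt}=\mathcal G_{tt}-2\mathcal L_tZ_t-\mathcal L_{tt}Z$, and we differentiate the formula for $Z$ three times. By (4.1)–(4.4),
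$$
\|Z_{tt}\|_{H^1}+\|\partial_t^3Z\|_{L^2}\le C_0N.\tag{4.5}
$$

**Step 4. The energy estimate.** The function $\psi=\partial_t^3H$ solves (2.4) with $b,f$ replaced by
$$
\begin{aligned}
b_*&=3G_t\nabla H_{tt}+3G_{tt}\nabla H_t+\partial_t^3G\,\nabla H+\partial_t^3b,\\
f_*&=\partial_t^3f-3m_t\partial_t^4H-3m_{tt}\partial_t^3H-\partial_t^3m\,H_{tt}.
\end{aligned}
$$
By (4.2)–(4.4), $\|\partial_tb_*\|_{L^2}+\|f_*\|_{L^2}\le C_MN$. Here $\partial_t^3G\,\nabla H_t$ and $\partial_t^3m\,H_{tt}$ are estimated in $L^3\times L^6$, and $\partial_t^4G\,\nabla H$ in $L^2\times L^\infty$. The energy identity gives
$$
\frac d{dt}\int m\psi_t^2+G\nabla\psi\cdot\nabla\psi+2b_*\cdot\nabla\psi\le C_MN^2 .
$$
Since $\|b_*(t)\|_{L^2}\le C_0+C_M\int_0^tN$, we obtain $N^2\le C_0+C_M\int_0^tN^2$. Hence $N\le C_0$ for small $T$.

By (4.3) and (4.5), $\mathcal T\xi\in\mathcal K(C_0,T)$, with $C_0$ independent of $M$. We choose $M=C_0$ and then $T_*$. ∎

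## 5. The nonlinear problem, proof of Theorem 2.1

We use Tonelli's method of delays. Let $\eta_\epsilon\ge0$ be a mollifier in $t$ supported in $[\epsilon,2\epsilon]$. Put
$$
\mathcal S_\epsilon\xi=\xi^a+\eta_\epsilon*(\xi-\xi^a),
$$
where $\xi-\xi^a$ is extended by zero to $t<0$. Then $\mathcal S_\epsilon$ maps $\mathcal K(M,T)$ to elements of $\mathcal K(M,T+\epsilon)$ that are smooth in time. By Proposition 4.1, the equation $\xi^\epsilon=\mathcal T\mathcal S_\epsilon\xi^\epsilon$ can be solved successively on $[0,\epsilon],[0,2\epsilon],\dots$, and $\xi^\epsilon\in\mathcal K(M,T_*)$.

The fields $\xi^\epsilon_{tt}$ are bounded in $C^{1,\alpha}$ and uniformly Lipschitz in time with values in $H^1$. Along a subsequence, $\xi^\epsilon$ and $\mathcal S_\epsilon\xi^\epsilon$ therefore converge in $C^2([0,T_*];C^1)$ to some $\xi\in\mathcal K(M,T_*)$. The corresponding functions $H^\epsilon$ converge weakly-$*$ in the spaces of Proposition 4.1. The limits satisfy (2.3) and (2.4) with $\tilde\xi=\xi$.

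Put $u=v$. Since $X_{tt}=Y_\xi\xi_{tt}+W\circ X$, equation (2.3) becomes $D_tu+\sigma\nabla h=0$. Hence
$$
D_t\operatorname{div}u=-\operatorname{div}(\sigma\nabla h)-\operatorname{tr}((\nabla u)^2).
$$
Let $\Theta=\mu D_th+\operatorname{div}u$. From (2.2) and $D_t\mu=(\gamma-1)\mu\operatorname{div}u$ we get
$$
D_t\Theta=(\gamma-1)\Theta\operatorname{div}u,\qquad\Theta|_{t=0}=0 .
$$
Thus $\Theta=0$, which integrates to $H=h_0J^{1-\gamma}$. This is the first equation of (1.2). The third equation holds by definition, and $u$ is tangent because $X$ preserves the faces. The stated regularity follows from $\xi\in\mathcal K(M,T_*)$ and $\sigma\nabla h=-X_{tt}\circ X^{-1}$.

Finally, (1.2) is symmetrizable, and the boundary flux $(h-h')(u-u')\cdot n$ of the difference of two solutions vanishes. The energy estimate gives uniqueness and $L^2$ stability of Lipschitz solutions. Interpolation with the uniform Hölder bounds, together with the equations, gives continuity in $C^1$. Uniqueness among entropy solutions was recalled in Section 1. ∎

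## 6. Obtuse corners (I): the diffracted wave

The notation of Sections 2–5 is no longer in force. Let $\omega\in(\pi/2,\pi)$ and $\lambda=\pi/\omega\in(1,2)$. Write $x=(x',z)$, with polar coordinates $(r,\theta)$ for $x'$. The variable $z$ is absent if $d=2$. Put
$$
\mathcal W=\{0<\theta<\omega\},\qquad U=\nabla(r^\lambda\cos\lambda\theta).
$$
Fix $\alpha$ with $\max\{(\lambda-1)/3,\,2\lambda-3\}<\alpha<\lambda-1$, and $s$ with $\lambda-1<s<\min\{1,3\alpha\}$.

Let $D'$ be an isosceles triangle that coincides with the sector for $r<4$. Set $D=D'$ if $d=2$, and $D=D'\times(\mathbb R/8\mathbb Z)$ if $d=3$. We use two classical facts about $H^1$ solutions $\varphi$ of the homogeneous Neumann problem in $D'$ [8, 22].

**(E1)** For $a\in\{0,\alpha\}$, one has $\|\nabla'\varphi\|_{H^{1+a}}\le C\|\Delta'\varphi\|_{H^a}$.

**(E2)** If $r^{-s}\Delta'\varphi\in L^2$, then $\varphi=\varphi(0)+Kr^\lambda\cos\lambda\theta+\varphi^\flat$, where
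$$
|K|+\|r^{-s}\nabla'^2\varphi^\flat\|_{L^2}+\|r^{-s-1}\nabla'\varphi^\flat\|_{L^2}\le C\|r^{-s}\Delta'\varphi\|_{L^2}.
$$

Consider potential flow with prescribed sources $w$ and $q$:
$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad u=\nabla\Phi+w,\\
h(\rho)=h(1)-\Phi_t-\frac12|u|^2-q,\\
\partial_n\Phi=0\ \text{ on }\partial D,\qquad(\Phi,\Phi_t)|_{t=0}=(\Phi_0,\Phi_1).
\end{cases}\tag{6.1}
$$
Write $\partial=(\partial_t,\nabla)$ and $\bar\partial=(\partial_t,\partial_z)$.

**Lemma 6.1.** *Let $\Phi_0,\Phi_1\in C^\infty(\overline D)$ vanish to infinite order on $\partial D$. Let $w,q\in C^{10}([0,1]\times\overline D)$ vanish near $t=0$, with $w=0$ on $\partial D$. If $\delta=\|(\Phi_0,\Phi_1)\|_{C^{30}}+\|(w,q)\|_{C^{10}}$ is small, then (6.1) has a solution on $[0,1]$ with*
$$
\sup_{t,z}\|\bar\partial^\beta\partial\Phi\|_{H^{1+\alpha}(D')}\le C\delta\qquad(|\beta|\le5).\tag{6.2}
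$$
*Such small solutions are unique, and their speed of propagation is at most $11/10$.*

*If $w=q=0$, let $\Phi^{\rm lin}$ solve the linear Neumann wave equation with the same data. Then $\Phi-\Phi^{\rm lin}$ satisfies (6.2) for $|\beta|\le4$, with $C\delta^2$ on the right.*

*Proof.* The equation is $\partial_\mu A^\mu=0$, where $A=-(\rho,\rho u)$ is the gradient of $p$ with respect to $\partial\Phi$. Its Jacobian $a^{\mu\nu}$ is symmetric and close to $\operatorname{diag}(1,-I)$. The difference of two solutions thus solves a linear wave equation with co-normal boundary condition, whose coefficients are Lipschitz in $t$. The energy identity in cones gives uniqueness and the bound on the speed.

**Step 1. Approximation.** Let $\Phi^a$ be the formal Taylor polynomial of degree $12$ in $t$, cut off so that it vanishes for $t\le-1/2$. Let $f$ be its residual for $t<0$, and $f=0$ for $t\ge0$. Then $\|f\|_{C^{10}}\le C\delta$. It suffices to solve $\partial_t\rho+\operatorname{div}(\rho u)=f$ with zero data at $t=-1$, since uniqueness then gives $\Phi=\Phi^a$ for $t\le0$.

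Let $\|\cdot\|_a$ be the norm of $L^2_zH^a(D')$. We use Galerkin's method with products of Neumann eigenfunctions of $D'$ and trigonometric functions of $z$. The projections $P_n$ commute with $\bar\partial$ and $\Delta'$. They are uniformly bounded in $\|\cdot\|_a$ for $0\le a\le1$. For the Galerkin solution, let $N_0,N_1,N_2$ be the suprema up to time $t$ of
$$
\sum_{|\beta|\le8}\|\bar\partial^\beta\partial\Phi\|_0,\qquad\sum_{|\beta|\le7}\|\bar\partial^\beta\partial\Phi\|_1,\qquad\sum_{|\beta|\le6}\|\bar\partial^\beta\partial\Phi\|_{1+\alpha}.
$$
Suppose that $N=N_0+N_1+N_2$ is small. In a product of factors $\bar\partial^\beta(\partial\Phi,w,q)$ of total order at most $9$, all factors but one have order at most $4$. These are $O(N+\delta)$ in $L^\infty_zH^{1+\alpha}$, so they are multipliers for all three norms.

**Step 2. Estimates.** Let $\psi=\bar\partial^\beta\Phi$ with $|\beta|\le8$. Then $\bar\partial^\beta(A^\mu-A^\mu(0))=a^{\mu\nu}\partial_\nu\psi+g^\mu$, where $\|g\|_0+\|g_t\|_0\le C(\delta+N^2)$. When we test with $\psi_t$, the mixed terms of top order cancel by symmetry. This leaves
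$$
\frac d{dt}\int\tfrac12a^{00}\psi_t^2-\tfrac12a^{jk}\partial_j\psi\,\partial_k\psi-g^j\partial_j\psi\le CN(\delta+N^2).
$$
Thus $N_0^2\le CN(\delta+N^2)$.

Next write $\rho=1-\Phi_t+B_0$ and $\rho u=\nabla\Phi+B$. Here $(B_0,B)$ is a smooth function of $(\partial\Phi,w,q)$ of size $O(|\partial\Phi|^2+|w|+|q|)$. Then
$$
\Delta'\Phi=\Phi_{tt}-\Phi_{zz}+P_n(f-\partial_tB_0-\operatorname{div}B).
$$
Applying $\bar\partial^\beta$ and (E1), we get
$$
N_1\le C(N_0+\delta+N^2),\qquad N_2\le C(N_1+\delta+N^2).
$$
By continuity, $N\le C\delta$ up to $t=1$. Compactness gives a solution, and Sobolev embedding in $z$ gives (6.2).

If $w=q=0$, then $\Phi-\Phi^{\rm lin}$ solves the linear wave equation with the quadratic source $\partial_tB_0+\operatorname{div}B$. Its initial time derivatives are $O(\delta^2)$. The same estimates, with one derivative fewer, prove the last assertion. ∎

**Lemma 6.2.** *There are data as in Lemma 6.1, arbitrarily small in $C^\infty$, even in $z$ and supported in $\{r\le1,|z|\le1\}$, for which the solution with $w=q=0$ satisfies*
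$$
\nabla'\Phi(t,x',0)=K(t)U(x')+o(r^{\lambda-1})\quad\text{as }r\to0,\tag{6.3}
$$
*uniformly in $t$. Moreover, $ce^{-1/t}\le K(t)\le C$ for $0<t\le1/4$, with $c>0$.*

*Proof.* **Step 1.** For any small data and $w=q=0$, the equation reads
$$
\rho^{\gamma-1}\Delta\Phi=\Phi_{tt}+2u\cdot\nabla\Phi_t+u\otimes u:\nabla^2\Phi .
$$
The field $\nabla'\Phi$ is Hölder continuous and tangent to both walls, so $|\nabla'\Phi|\le C\delta r^\alpha$. By Lemma 6.1,
$$
|\Delta'\Phi^{\rm lin}|\le C\delta,\qquad|\Delta'(\Phi-\Phi^{\rm lin})|\le C\delta^2\big(1+r^{2\alpha}|\nabla'^2\Phi|\big).
$$
Hardy's inequality and (6.2) bound $r^{-\alpha}\nabla'^2\Phi$ in $L^2(D')$. Since $s<\min\{1,3\alpha\}$, we may apply (E2) at $z=0$. It gives
$$
|K(t)-K^{\rm lin}(t)|\le C\delta^2.\tag{6.4}
$$
On the annular sector $\{1<r<2\}$, the function $(\nabla'\Phi-KU)(L\,\cdot)$ is $O(L^s)$ in $H^1$ and $O(1)$ in $H^{1+\alpha}$ as $L\to0$. By interpolation it is $O(L^{s'})$ in $L^\infty$ for every $s'<s$. This proves (6.3).

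**Step 2.** Let $k(t)=e^{-1/t}$ for $t>0$, and $k(t)=0$ otherwise. Put
$$
\varphi(t,r)=c_\lambda r^\lambda\int_{-1}^1k(t+ra)(1-a^2)^{\lambda-1/2}\,da,
$$
where $c_\lambda$ is chosen so that $\varphi=k(t)r^\lambda+O(r^{\lambda+2})$. By Poisson's formula for the Euler–Poisson–Darboux equation, $\varphi\cos\lambda\theta$ solves the Neumann wave equation in the sector.

Choose $\Theta\in C_c^\infty(0,\omega)$ with $\frac2\omega\int\Theta\cos\lambda\theta\,d\theta=1$. Choose an even $\chi\in C^\infty_c(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Set
$$
\Phi_j=\epsilon\,\partial_t^j\varphi(0,r)\,\Theta(\theta)\chi(r)\chi(z),\qquad j=0,1.
$$
Every derivative of these functions is $O(\epsilon e^{-0.95/r})$. So they are smooth and vanish to infinite order on $\partial D$.

Fix $t\le1/4$. Multiply the data by a cutoff equal to $1$ for $r\le5t/4$ and to $0$ for $r\ge3t/2$. By finite speed of propagation, this changes neither $K(t)$ nor $K^{\rm lin}(t)$. Projection onto $\cos\lambda\theta$ shows that $K^{\rm lin}(t)=\epsilon e^{-1/t}$. The truncated data have $\delta\le C\epsilon e^{-0.6/t}$, so (6.4) gives
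$$
K(t)=\epsilon e^{-1/t}+O(\epsilon^2e^{-1.2/t}).
$$
The lemma follows for all small $\epsilon>0$. ∎

## 7. Obtuse corners (II): growth of a Reynolds stress

This section proves the following proposition. Its equations are understood as in (1.3), with test functions reaching the boundary.

**Proposition 7.1.** *Let $0<T\le1/4$, and take the data of Lemma 6.2. There are continuous functions $(\rho,u,R,Q)$ on $[0,T]\times\overline D$, with $R$ symmetric, such that*
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u+pI+R)=0,\\
&\partial_t\big(E+\tfrac12\operatorname{tr}R\big)+\operatorname{div}\big((E+p)u+Q\big)\le0 .
\end{aligned}\tag{7.1}
$$
*Up to some time $t_0\in(0,T)$, the pair $(\rho,u)$ is the flow of Lemma 6.2 and $(R,Q)=0$. The functions $\rho-1,u,R$ are small and supported in $\{r\le2,|z|\le2\}$.*

*Moreover, there are a constant $M$ and a nonempty open set $\mathcal O\subset(t_0,T)\times D$ such that $(R,Q)=0$ in $((0,T)\times D)\setminus\mathcal O$, while*
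$$
R>0,\qquad|R|+|Q|\le M\lambda_{\min}(R)\quad\text{in }\mathcal O.\tag{7.2}
$$

We need two lemmas. The first is a weighted version of Bogovskii's construction [2]. Put $\varpi_\ell(x)=(1-|x|^2/\ell^2)_+$.

**Lemma 7.1.** *There are linear operators $\mathcal R_\ell$ (with symmetric matrix values) and $\mathcal B_\ell$, and functions $\eta_\ell\ge0$, with the following properties. Let $f,e$ be bounded and supported in $\overline{\mathcal W\cap B_\ell}$, with $\int f_3=0$ if $d=3$. Then*
$$
\int_{\mathcal W}\mathcal R_\ell f:\nabla\phi=-\int_{\mathcal W}f\cdot\phi,\qquad\int_{\mathcal W}\mathcal B_\ell e\cdot\nabla\varphi=-\int_{\mathcal W}\Big(e-\eta_\ell\!\int e\Big)\varphi
$$
*for all Lipschitz $\varphi$ and tangent Lipschitz $\phi$. If $|f|,|e|\le\varpi_\ell^k$ with $k\ge1$, then*
$$
|\mathcal R_\ell f|+|\ell(\partial_\ell\mathcal R_\ell)f|+|\mathcal B_\ell e|\le C\ell\,\varpi_\ell^{k+1}.\tag{7.3}
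$$

*Proof.* We construct the operators for $\ell=1$ and then rescale. Let $\eta\ge0$ be a test function of integral one, supported in a small ball in $\mathcal W\cap B_{1/4}$ centered on the bisector. Define
$$
\begin{aligned}
\mathcal Be(x)&=\int(x-y)\,e(y)\int_1^\infty\eta(y+a(x-y))\,a^{d-1}\,da\,dy,\\
R^\flat(x)&=-\int(x-y)\otimes(x-y)\int_1^\infty f(y)\cdot\nabla\eta(y+a(x-y))\,a^d\,da\,dy,\\
f^\natural(x)&=-\int(f(y)\cdot\nabla\eta(x))(x-y)\,dy .
\end{aligned}
$$
Integrate the derivative of the test function along the segments from $y$ to $\operatorname{supp}\eta$. This gives the identity for $\mathcal B$. Since $f(y)=-\int(f(y)\cdot\nabla\eta(x))(x-y)\,dx$, it also gives
$$
\int f\cdot\phi=\int f^\natural\cdot\phi-\int R^\flat:\nabla\phi .
$$

The remainder $f^\natural$ depends only on the moments of $f$ of order at most one, and $\int f^\natural=\int f$. We treat it by a finite rank operator. If $d=3$, write $f_3^\natural=\operatorname{div}N$, with $N$ smooth and supported in the small ball. Subtracting $\operatorname{div}(e_3\otimes N+N\otimes e_3-N_3e_3\otimes e_3)$ leaves a horizontal field. In either dimension, write the horizontal field as $g_1n_1+g_2n_2$, where $n_i$ are the normals of $\mathcal W$. It is the divergence of
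$$
\sum_iG_i\,n_i\otimes n_i,\qquad G_i(x)=\int_{-\infty}^0g_i(x+an_i)\,da .
$$
Within $\overline{\mathcal W}$, the support of $G_i$ lies in $B_{1/2}$ and meets only the $i$-th face. Hence there is no boundary term against tangent fields. This defines $\mathcal R$.

Both kernels above are $O(|x-y|^{1-d})$, and vanish unless $x$ lies on a segment from $y$ to $B_{1/4}$. If $|x|\ge1/2$ and $|y|\le1$, this forces $|y|\ge|x|$ and $|x-y|\le3(1-|x|)$. The bounds for $\mathcal R$ and $\mathcal B$ follow. Applying $\ell\partial_\ell$ only replaces $\eta$ and the finitely many smooth tensors by others with the same supports. This proves (7.3). ∎

The second lemma provides a growing perturbation of the corner flow $U$ that releases more energy than its stress contains.

**Lemma 7.2.** *Let $\nu=1/(2-\lambda)$. For all large $\Lambda$ there are smooth horizontal fields $W,g$ and a smooth symmetric tensor $S_1\ge0$ such that*
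$$
W+(\operatorname{curl}W)U+\nabla(U\cdot W)+\operatorname{div}S_1=g,\tag{7.4}
$$
$$
|g|\le Ce^{-\Lambda/2},\qquad\int\operatorname{tr}S_1=1,\qquad\int U\cdot W\le-1 .
$$
*They are even in $z$ and compactly supported in $\mathcal W\cap B_{\varrho/2}$, where $\varrho=C\Lambda^\nu$. The constant $C$ is independent of $\Lambda$.*

*Proof.* The horizontal eigenvalues of $\nabla U$ are $\pm\lambda(\lambda-1)r^{\lambda-2}$. They are unbounded because $\omega>\pi/2$. Hence there are a horizontal unit vector $e$ and a ball compactly contained in $\mathcal W$, centered on $z=0$, on which $e\cdot(\nabla U)e\le-2$. Let $S_1=\chi\,e\otimes e$, where $\chi\ge0$ is a test function in this ball, even in $z$, with integral one.

Let $\phi_a$ be the flow of $U$. The trajectories from $\operatorname{supp}\chi$ conserve $r^\lambda\sin\lambda\theta>0$, so they stay in the open wedge. Along them, $r^\lambda\cos\lambda\theta$ increases at the rate $|U|^2\ge c$. Thus $r\to\infty$ and $\nabla U\to0$ uniformly, which gives $|(\nabla\phi_a)^{-1}|\le Ce^{a/2}$. Also $r\le C(1+a)^\nu$, since $|U|=\lambda r^{\lambda-1}$.

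Regard $g_0=\operatorname{div}S_1$ as a one-form, and set
$$
W=-\int_0^\Lambda e^{-a}(\phi_a)_*g_0\,da,\qquad g=e^{-\Lambda}(\phi_\Lambda)_*g_0 .
$$
Then $W+\mathcal L_UW=g-g_0$, where $\mathcal L_UW=(\operatorname{curl}W)U+\nabla(U\cdot W)$ is the Lie derivative. This is (7.4). The flow preserves both $U$ and volume, so
$$
\int U\cdot W=-(1-e^{-\Lambda})\int U\cdot g_0=(1-e^{-\Lambda})\int S_1:\nabla U\le-1 .\qquad∎
$$

*Proof of Proposition 7.1.* We choose first $\Lambda$ large, then an exponent $b>11\nu$ large, and finally $t_0\in[T/2,T)$ close to $T$. Constants $C_\Lambda$ do not depend on $b$. The symbol $o(1)$ refers to $t_0\to T$, with $\Lambda$ and $b$ fixed.

**Step 1. The mean flow.** Let $K=K(t_0)$ and $\rho_c=\rho(t_0,0)$. By Lemma 6.2, $K$ lies between positive constants independent of $t_0$. For $\tau=t-t_0>0$, put
$$
L=(K\tau/b)^\nu,\qquad V=KL^{\lambda-1},\qquad y=x/L,\qquad\ell=\varrho L,\qquad\varpi=\varpi_\ell(x),\qquad\kappa=e^{-\Lambda/4}.
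$$
Then $V/L=b/\tau$. Define $w=q=0$ for $\tau\le0$, and otherwise
$$
w=\tau^bW(y),\qquad q=\tau^bV\,\Pi(y),\qquad\Pi=-U\cdot W+\kappa\varpi^{12}.
$$
Cut these functions off between $\tau=T-t_0$ and $\tau=2(T-t_0)$. Each derivative costs at most a factor $C\tau^{-\nu}$, so their $C^{10}$ norms are $o(1)$.

Let $(\Phi,\rho,u)$ be the solution of (6.1) with these sources. By uniqueness, $\Phi$ is even in $z$ and agrees with the solution of Lemma 6.2 up to time $t_0$. Set
$$
\mathcal O=\{t_0<t<T,\ x\in\mathcal W\cap B_\ell\}.
$$
By (6.2), $\rho_t$ is bounded and $\rho=\rho_c+o(1)$ in $\mathcal O$.

The fields $\bar\partial\nabla'\Phi$ are Hölder continuous and vanish on the edge, so they are $O(r^\alpha)$. By evenness, $\Phi_z$ and $\Phi_{tz}$ are $O(|z|)$. Since $\tau=bL^{2-\lambda}/K$ and $\alpha>2\lambda-3$, we have $(\tau+L)L^\alpha+L+b\tau^b=o(V)$. Together with (6.3) at time $t_0$, this gives
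$$
u/V=U(y)+o(1),\qquad\tau u_t/V=o(1)\qquad\text{for }y\in\operatorname{supp}W.\tag{7.5}
$$

**Step 2. The stress.** The functions $\rho,u$ are bounded and belong to $H^1$, so the chain rule applies. Equations (6.1) yield
$$
\begin{aligned}
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u+pI)&=f:=\rho\big(w_t+(\operatorname{curl}w)u-\nabla q\big),\\
\partial_tE+\operatorname{div}((E+p)u)&=u\cdot f=\rho u\cdot(w_t-\nabla q).
\end{aligned}\tag{7.6}
$$
Here $w_t=\tau^bVL^{-1}\big(W-\frac\nu b\,y\cdot\nabla W\big)$. By (7.4),
$$
f+\rho_c\tau^bV\operatorname{div}_x\big(S_1(y)+\kappa\varpi^{12}I\big)=\rho_c\tau^bVL^{-1}F,
$$
where, with all profiles evaluated and differentiated in $y$,
$$
F=g+\Big(\frac\rho{\rho_c}-1\Big)\big(W+(\operatorname{curl}W)U-\nabla\Pi\big)+\frac\rho{\rho_c}\Big((\operatorname{curl}W)\Big(\frac uV-U\Big)-\frac\nu b\,y\cdot\nabla W\Big).
$$
If $d=3$, the component $F_3$ is odd in $z$, so its integral vanishes. By Step 1,
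$$
|F|\le\big(Ce^{-\Lambda/2}+C_\Lambda/b+o(1)\big)\varpi^{11},\qquad|\tau\partial_tF|\le C_\Lambda\varpi^{10},
$$
where $\partial_t$ is taken at fixed $x$. Define
$$
R=\rho_c\tau^bVS,\qquad S=S_1(y)+\kappa\varpi^{12}I-L^{-1}\mathcal R_\ell F .
$$
Then $\operatorname{div}R=-f$ against tangent test fields. This gives the second line of (7.1).

As $\Lambda\to\infty$, we have $\varrho e^{-\Lambda/2}/\kappa\to0$ and $\kappa\varrho^d\to0$. By (7.3), our order of choices therefore ensures
$$
\tfrac12\kappa\varpi^{12}I\le S\le C_\Lambda\varpi^{12}I,\qquad|\tau\partial_tS|\le C_\Lambda\varpi^{11},\qquad\int\operatorname{tr}S\,dy\le\tfrac32 .\tag{7.7}
$$

**Step 3. The energy inequality.** Put
$$
e=\tfrac12\partial_t\operatorname{tr}R+\rho u\cdot w_t-\rho u\cdot\nabla q .
$$
By (7.7) and $b/\tau=V/L$,
$$
\big|\partial_tR-\rho_c\tau^bV^2L^{-1}S\big|\le C_\Lambda b^{-1}\tau^bV^2L^{-1}\varpi^{11}.
$$
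The continuity equation gives
$$
\int\rho u\cdot\nabla q\,dx=\int\rho_tq\,dx=O(\tau^bVL^d)=o(\tau^bV^2L^{d-1}).
$$
Using (7.5), we conclude that
$$
\int e\,dx\le\rho_c\tau^bV^2L^{d-1}\Big(\frac12\int\operatorname{tr}S\,dy+\int U\cdot W\,dy+\frac{C_\Lambda}b+o(1)\Big)<0,
$$
because the two integrals in parentheses contribute at most $\frac34-1$.

Set $Q=-\mathcal B_\ell e$. By (7.6), the left side of the third line of (7.1) equals
$$
e+\operatorname{div}Q=\eta_\ell\int e\,dx\le0 .
$$
Finally, $|e|\le C_\Lambda\tau^bVL^{-1}\varpi^{11}$, so $|Q|\le C_\Lambda\tau^bV\varpi^{12}$ by (7.3). With (7.7), this proves (7.2). The functions $R,Q$ are continuous because the kernels are weakly singular, and they tend to zero as $\tau\to0$. The statement on supports follows from finite speed of propagation. ∎

## 8. Non-uniqueness, proofs of Theorems 2.2 and 2.3

We now use the convex integration method of De Lellis–Székelyhidi [9, 10]. The energy flux is included among the unknowns, as in Gebhard–Kolumbán [16] and Markfelder [24]. Those two papers concern $d=2$, so we give the argument.

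**Lemma 8.1.** *In the situation of Proposition 7.1, there are uncountably many bounded fields $v$, equal to $u$ outside $\mathcal O$, such that $(\rho,v)$ is an entropy solution in $D$ on $[0,T]$.*

*Proof.* Put
$$
\zeta_\rho(v)=\big(\rho v,\ \rho v\otimes v,\ \rho(\tfrac12|v|^2+h(\rho))v\big),\qquad\mathcal K_\rho=\{\zeta_\rho(v):|v|\le M'\},
$$
where $M'$ is a large constant. Put also $\bar\zeta=(\rho u,\ \rho u\otimes u+R,\ (E+p)u+Q)$.

**Step 1. The convex hull.** Let $v$ be a random vector with mean $u$, covariance $\Sigma$ and third moment $j=\mathbb E\,|v-u|^2(v-u)$. Then
$$
\mathbb E\,\zeta_\rho(v)=\Big(\rho u,\ \rho u\otimes u+\rho\Sigma,\ (E+p)u+\rho\big(\tfrac12(\operatorname{tr}\Sigma)u+\Sigma u+\tfrac12j\big)\Big).
$$
The right side is a homeomorphism in $(u,\Sigma,j)$. By (7.2), for some $M_1$ all values of $\bar\zeta$ in $\mathcal O$ correspond to points of the open set
$$
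\{|u|<1,\ 0<\Sigma<I,\ |j|<M_1\lambda_{\min}(\Sigma)\}.
$$

Each point of this set is realized by a random vector with a uniform bound. Indeed, write $j=|j|e$ and $a=\lambda_{\min}(\Sigma)$. Along $e$, take the centered distribution on two points $a_+>0>-a_-$ with $a_+a_-=a$ and $a_+-a_-=|j|/a$. Add $u$ and an independent bounded symmetric vector with covariance $\Sigma-a\,e\otimes e$. Thus, for large $M'$, we have $\bar\zeta\in\operatorname{int}\operatorname{co}\mathcal K_\rho$ throughout $\mathcal O$.

**Step 2. Localized waves.** Perturbations $(m,\mathsf T,\mathsf F)$ of $\bar\zeta$ are required to solve
$$
\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}\mathsf T=0,\qquad\tfrac12\partial_t\operatorname{tr}\mathsf T+\operatorname{div}\mathsf F=0.\tag{8.1}
$$
Fix a value of $\rho$ and vectors $v_1\ne v_2$. Put $w=\rho(v_1-v_2)$ and $\bar v=\frac12(v_1+v_2)$. Choose a unit vector $\xi\perp w$, and let $c=\bar v\cdot\xi$. Then
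$$
\hat\zeta:=\zeta_\rho(v_1)-\zeta_\rho(v_2)=(w,\ w\otimes\bar v+\bar v\otimes w,\ \hat{\mathsf F}),\qquad\hat{\mathsf F}\cdot\xi=c\,w\cdot\bar v .
$$
Hence $k=\hat{\mathsf F}-c(w\cdot\bar v)\xi+c^2w$ is orthogonal to $\xi$. Define the vector operators
$$
\mathsf A=w\partial_\xi-\xi\partial_w,\qquad\mathsf B=\bar v\partial_\xi-\xi(\partial_t+\partial_{\bar v}),\qquad\mathsf C=\xi(w\cdot\mathsf B)-w(\xi\cdot\mathsf B).
$$
They satisfy $\operatorname{div}\mathsf A=0$, $\operatorname{div}\mathsf B=-\partial_t\partial_\xi$ and $\operatorname{div}\mathsf C=\mathsf A\cdot\mathsf B$. Therefore, for every $\varphi$,
$$
m=\mathsf A\partial_\xi\varphi,\qquad\mathsf T=(\mathsf A\otimes\mathsf B+\mathsf B\otimes\mathsf A)\varphi,\qquad\mathsf F=-\partial_t\mathsf C\varphi+(k\partial_\xi-\xi\partial_k)\partial_\xi\varphi
$$
solve (8.1). For a cutoff $\chi$ and $\varphi=-n^{-2}\chi\sin n(\xi\cdot x-ct)$, this solution equals $\chi\hat\zeta\sin n(\xi\cdot x-ct)+O(1/n)$.

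**Step 3. The Baire argument.** Let $\mathcal X_0$ consist of the functions $\bar\zeta+\zeta'$ with values in $\operatorname{int}\operatorname{co}\mathcal K_\rho$, where $\zeta'\in C_c^\infty(\mathcal O)$ solves (8.1). Its weak closure $\mathcal X$ in $L^2(\mathcal O)$ is compact and metrizable.

By Carathéodory's theorem, an interior point $\zeta$ of the hull is a convex combination $\sum a_i\zeta_i$ of boundedly many points of $\mathcal K_\rho$. Let $a_1$ be the largest weight, and let $i$ maximize $a_i|\zeta_i-\zeta_1|$. The segment with endpoints $\zeta\pm\frac12a_i(\zeta_i-\zeta_1)$ lies in the interior, and its length is at least $c\operatorname{dist}(\zeta,\mathcal K_\rho)$. Use Step 2 on finitely many small disjoint balls. For each $\zeta\in\mathcal X_0$, this gives $\zeta_n\in\mathcal X_0$ with
$$
\zeta_n\rightharpoonup\zeta,\qquad\liminf\|\zeta_n-\zeta\|_{L^2}^2\ge c\int_{\mathcal O}\operatorname{dist}^2(\zeta,\mathcal K_\rho).
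$$

By a diagonal argument, every continuity point of the inclusion $\mathcal X\to L^2$ takes values in $\mathcal K_\rho$ almost everywhere. The inclusion is of Baire class one, so these points are residual. An isolated point of $\mathcal X$ would be a continuity point lying in $\mathcal X_0$. This is impossible, because $\Sigma=0$ on $\mathcal K_\rho$ and $\Sigma>0$ in the interior of the hull. Hence there are uncountably many continuity points.

Each of them has the form $\zeta_\rho(v)$ for a bounded field $v$. Adding (7.1) and (8.1) gives (1.3) for $(\rho,v)$. ∎

*Proof of Theorem 2.2.* By scaling, we may assume that $\Omega$ coincides with the wedge in $B_5$.

Suppose first that $\omega<\pi$. Take the data of Lemma 6.2, with
$$
u_0=\nabla\Phi_0,\qquad h(\rho_0)=h(1)-\Phi_1-\tfrac12|u_0|^2 .
$$
For every $T\le1/4$, Proposition 7.1 and Lemma 8.1 give uncountably many entropy solutions in $D$. They equal $(1,0)$ outside $\{r\le2,|z|\le2\}$, so they extend by this state to entropy solutions in $\Omega$.

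If $\pi<\omega<2\pi$, we halve the corner, as is done for incompressible flow in [21]. Since $\omega/2\in(\pi/2,\pi)$, the construction applies in one half. Reflect the solutions across the bisecting plane. The reflected data are smooth, because $(\rho_0-1,u_0)$ vanishes to infinite order on that plane. Conditions (1.3) reduce to those in one half, with symmetrized test functions. These are admissible, since a symmetrized vector field is tangent to the bisecting plane. ∎

*Proof of Theorem 2.3.* Assume (1). A polygon or polyhedron without re-entrant angles is convex. If $d=3$ and $k$ faces meet at a vertex, the spherical polygon at that vertex has area at most $2\pi-k\pi/2$. Hence $k=3$. Thus $\Omega$ is a curvilinear polyhedron satisfying (A1)–(A2), and Theorem 2.1 gives (2).

Weak–strong uniqueness shows that (2) implies (3). By Theorem 2.2, (3) implies (1). ∎
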